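\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{algorithmic}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\usepackage[a4paper,margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\col}{col}

\title{Nearly Linear Time Algorithms for Order, Membership\\ and Solvability in Large-Base Permutation Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study three basic problems for a group $G$ given by $d$ permutations of $n$ points: computing its order, testing membership, and testing solvability. Since 1991, nearly linear time randomized algorithms have been known for {\it small-base} groups, where $\log|G|$ is polylogarithmic in $n$. Without this restriction, the known bounds are $\tilde O(n^3)$ for order and membership and $\tilde O(n^2)$ for solvability, even for two generators.

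We compute the order and test membership in randomized time $dn(\ell+\log n)^{O(1)}$, where $\ell$ is the number of composition factors of $G$. This is nearly linear for all small-base groups, and also for all primitive groups and all actions of simple groups. We further test the solvability of {\it every} permutation group in randomized time $O(dn\log n+n\log^4n)$.

Our verification step adapts Bshouty's tester for abelian groups, which constructs an explicit candidate group and then tests a map for being an isomorphism. Our main tool is a procedure that, with $O(d\log N+\log^3N)$ group operations, produces elements that mix an arbitrary unknown action of degree at most $N$, regardless of the order of the group.
\end{abstract}

\section{Introduction}
Let $G$ be the group generated by $d$ given permutations of an $n$-element set $\Omega$. Consider the tasks of finding $|G|$ and of deciding whether another given permutation lies in $G$. The input has size $\Theta(dn)$, and we call an algorithm {\it nearly linear} if it runs in time $dn\log^{O(1)}n$.

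Sims~\cite{Sims} introduced the standard method for both tasks, and Furst, Hopcroft and Luks~\cite{FHL} proved a polynomial bound. For bounded $d$, Babai, Luks and Seress~\cite{BLS} reached $\tilde O(n^4)$, and Babai et al.~\cite{BCFLS} gave a Monte Carlo algorithm with time $\tilde O(n^3)$. Babai, Cooperman, Finkelstein and Seress~\cite{BCFS} achieved Monte Carlo time $dn\log^{O(1)}(n|G|)$. Their algorithm is nearly linear for small-base groups, and a large library of algorithms has been built on it; see~\cite{Seress}.

We address the problem of extending nearly linear time to large-base groups. To our knowledge, no subquadratic worst-case bound has been published for the order of a primitive group. The fast recognition methods for large primitive groups~\cite{LNPS,Unger} assume a supply of random elements, and the samplers of Babai~\cite{Babai91}, Cooperman~\cite{Cooperman} and Dixon~\cite{Dixon08} use at least $\log|G|$ multiplications, which is already quadratic time for $\Sym(n)$. Large alternating groups are also the exceptional case in the recent block-finding algorithm of Beals~\cite{Beals}.

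We show that $\log|G|$ can be replaced by the {\it composition length} $\ell(G)$, the number of factors in a composition series of $G$. Note that $\ell(G)\le\log|G|$, while $\ell(\Sym(n))=2$ for $n\ge5$.

\begin{theorem}\label{Order}
There is a randomized algorithm that, given $d$ generators of $G\le\Sym(\Omega)$ and $g\in\Sym(\Omega)$, with probability at least $1-1/n$ computes $|G|$ and decides whether $g\in G$ within time
$$dn\,(\ell(G)+\log n)^{O(1)}.$$
The algorithm is not given $\ell(G)$.
\end{theorem}

Every primitive group has $\ell(G)\le\frac83\log n$~\cite{GPRV}. So the algorithm is nearly linear for all primitive groups. It is also nearly linear for every action, transitive or not, of a simple or symmetric group.

Theorem~\ref{Order} does not improve the cubic bound for groups with very long composition series. Removing $\ell(G)$ entirely would give a nearly linear algorithm for matrix rank: the rows of a binary matrix, read as products of disjoint transpositions, generate a group of order $2^{\rm rank}$.

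For solvability, the best general bound we know is $\tilde O(n^2)$ for bounded $d$, from the normal closure algorithm of~\cite{BCFLS}. Here we need no restriction on the group.

\begin{theorem}\label{Solv}
There is a randomized algorithm that tests the solvability of any permutation group in time $O(dn\log n+n\log^4n)$. It always accepts a solvable group, and it rejects a nonsolvable group with probability at least $1-1/n$.
\end{theorem}

Both results rest on the following theorem. Its cost depends on the degree of an action and not on the order of the group.

\begin{theorem}\label{Mix}
There is a randomized algorithm that, given $d$ generators of a group $G$ and $N\ge2$, performs $O(d\log N+\log^3N)$ multiplications and inversions and outputs $a_1,\ldots,a_t\in G$, where $t=O(\log N)$. For every fixed action of $G$ on at most $N$ points, with probability at least $1-1/N$, all $x$ and all $y\in x^G$ satisfy
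$$\frac{1-1/N}{|x^G|}\le\Pr_{e\in\{0,1\}^t}\left[x^{a_1^{e_1}\cdots a_t^{e_t}}=y\right]\le\frac{1+1/N}{|x^G|}.$$
\end{theorem}

The proof of Theorem~\ref{Mix} is elementary. Theorems~\ref{Order} and~\ref{Solv} use published consequences of the classification of finite simple groups. We have not optimized the constants or the exponent in Theorem~\ref{Order}, and they are large.

Section~\ref{Tech} explains the technique and Section~\ref{Prelim} collects the preliminaries. Section~\ref{SecMix} proves Theorem~\ref{Mix}, and Section~\ref{SecSolv} derives the solvability test. Section~\ref{SecStab} treats pointwise stabilizers, which we use in Section~\ref{SecOrder} for order and membership.

\section{Our Technique}\label{Tech}
Our verification step for order and membership adapts Bshouty's tester for abelian groups~\cite{Bshouty}. It runs a structure-finding routine under a time budget, although that routine is guaranteed to work only on good inputs. From the output it writes down an explicit group $\Gamma$. It then tests whether a map between $\Gamma$ and the input is an isomorphism, and the delicate part is testing injectivity without tabulating the map.

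Our algorithm has a similar outline. We guess a bound on $\ell(G)$ and search, under a budget, for a small set $B\subseteq\Omega$ whose pointwise stabilizer $H$ is a product of alternating groups extended by signs. This gives an explicit group $\Gamma$ and a restriction map $\Psi:H\to\Gamma$. Correctness rests on three facts:
\begin{enumerate}
\item If the guess is large enough, then the search ends within its budget and $\Psi$ is an isomorphism.
\item In that case, bijectivity of $\Psi$ is certified by the orbits of $H$ on short tuples. This certificate is sound for every group.
\item The required orbits can be computed in nearly linear time in every group.
\end{enumerate}

The third fact comes from Theorem~\ref{Mix}, whose proof has a step resembling an argument in~\cite{Bshouty}. There, a collision test shows only that an exceptional set has small constant density. Translation by group elements then shows that its density is at most a constant times the error of the homomorphism test. Our counterpart is Lemma~\ref{Close}: under a collision bound, two nearly invariant sets that are roughly equal differ by at most a constant times their boundaries. Consequently, one new generator can enlarge all nearby small cuts at once, with no union bound over cuts.

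\subsection{Other Sources}
Products $a_1^{e_1}\cdots a_t^{e_t}$ are the cubes of Babai and Szemer\'edi~\cite{BS}. Extending a cube by its own random elements is the Fibonacci cube method~\cite{Cooperman,Dixon08}. That method was analyzed for the regular action, where some generator moves any proper subgroup entirely off itself. In a general action, the generators may move only one point out of a large set, and this is the difficulty we must overcome. The growth of cuts under random walks was studied and used for ordinary graphs in~\cite{KL,GHSW}. Treating alternating factors separately goes back to~\cite{BLS}, and the supports of Section~\ref{SecOrder} also appear in~\cite{Babai16}.

\section{Permutation Groups and Preliminary Results}\label{Prelim}
Groups act on the right, logarithms are to base $2$, and $n\ge2$. Multiplying or inverting permutations takes time $O(n)$.

\subsection{Basic Facts in Permutation Groups}
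We write $G_x$ for a point stabilizer, $G_{(B)}$ for the pointwise stabilizer of $B$, and $G'$ for the derived subgroup. A {\it section} is a quotient of a subgroup. A simple section of $G$ is a section of some composition factor of $G$. A {\it component} is a subnormal quasisimple subgroup. We use the following known results.

\begin{enumerate}[label=(F\arabic*)]
\item\label{FCam} A finite $6$-transitive group is alternating or symmetric. A primitive group of degree $\nu$ whose socle is not a product of alternating groups has order $2^{O(\log^2\nu)}$. The outer automorphism group of a finite simple group is solvable. See~\cite{Cameron,DM}.
\item\label{FDix} A solvable subgroup of $\Sym(n)$ has derived length at most $\frac52\log_3n$~\cite{Dixon68}.
\item\label{FClo} If two subgroups of $\Sym(\Omega)$ have the same orbits on $\Omega^3$ and one is solvable, then so is the other~\cite{OPVV}.
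\item\label{FInd} Let $\lambda\ge3$ be an integer and $|\Sigma|\ge4\lambda$. If $K\le\Alt(\Sigma)$ has index at most $2^\lambda$, then $K$ stabilizes a set $\sigma$ with $|\sigma|\le\lambda$ and contains $\Alt(\Sigma\setminus\sigma)$. This is a special case of~\cite[Theorem~5.2A]{DM}.
\item\label{FFit} The elements of a finite group $G$ that induce inner automorphisms on all chief factors form the generalized Fitting subgroup $F^*(G)$. It is the central product of the Fitting subgroup and the components~\cite[Section~X.13]{HB}.
\item\label{FSch} For $m\ge8$, every automorphism of $\Alt(m)$ is induced by $\Sym(m)$~\cite{DM}. A quasisimple group with central quotient $\Alt(m)$ is either $\Alt(m)$ or its double cover. In the double cover, every preimage of a double transposition has order $4$~\cite{Schur}.
\item\label{FSco} A proper subdirect product of finite nonabelian simple groups projects, on some two coordinates, onto the graph of an isomorphism~\cite{Scott}.
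\end{enumerate}

\subsection{The Model Group}
Let $\Delta$ be a disjoint union of sets $\Delta_1,\ldots,\Delta_r$, each of size at least $8$. For a permutation $g$ that preserves every $\Delta_i$, let $\sgn(g)\in\mathbb F_2^r$ list its parities on these sets. For a subspace $V\le\mathbb F_2^r$, define
$$\Gamma(\Delta,V)=\Big\{g\in\prod_i\Sym(\Delta_i)\ :\ \sgn(g)\in V\Big\}.$$
This group has order $|V|\prod_i(|\Delta_i|!/2)$. We allow $r=0$.

\begin{lemma}\label{Onto}
Suppose $H$ acts $6$-transitively on each $\Delta_i$ and transitively on $\Delta_i\times\Delta_j$ for all $i\ne j$. Then restriction to $\Delta$ maps $H$ onto $\Gamma(\Delta,\sgn(H))$.
\end{lemma}
\begin{proof}
By~\ref{FCam}, $H'$ induces a subdirect product of the groups $\Alt(\Delta_i)$. It suffices to show that this is the full product. Otherwise, by~\ref{FSco} and~\ref{FSch}, some bijection $\Delta_i\to\Delta_j$ with $i\neq j$ commutes with $H'$. Its graph and the complement of its graph are the two $H'$-orbits on $\Delta_i\times\Delta_j$. They have different sizes, so $H$ preserves each of them, a contradiction.
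\end{proof}

\subsection{Random Subproducts}
A {\it random subproduct} of a list $T=(g_1,\ldots,g_m)$ is $g_1^{e_1}\cdots g_m^{e_m}$ for a uniform $e\in\{0,1\}^m$. Put $T^{-1}=(g_m^{-1},\ldots,g_1^{-1})$. Products and powers of lists denote concatenation. The next lemma follows~\cite{BCFLS}.

\begin{lemma}\label{Merge}
Let $K$ act on at most $N$ points. Suppose a random $h\in K$ satisfies $\Pr[C^h\ne C]\ge1/4$ for every nonempty set $C$ that lies in a $K$-orbit and has at most half its size. Then $m$ independent copies of $h$ generate a group with the same orbits as $K$, except with probability $N(7/8)^m$.

A random subproduct of any generating list of $K$ satisfies the hypothesis.
\end{lemma}
\begin{proof}
By taking complements, the hypothesis holds for all nonempty proper subsets of orbits. Suppose the copies drawn so far generate a group with $c$ orbits that are not $K$-orbits. The next copy moves at least $c/4$ of them in expectation, and every moved orbit merges with another. So the new value of $c$ has expectation at most $7c/8$. Markov's inequality gives the first claim.

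For the second, let $g_i$ be the first generator with $C^{g_i}\ne C$, and fix all exponents except $e_i$. The two values of $e_i$ give different images of $C$.
\end{proof}

\section{Mixing an Unknown Action}\label{SecMix}
This section proves Theorem~\ref{Mix}.

\subsection{The Algorithm}
Let $t=\lceil c_1\log N\rceil$, where $c_1$ is a sufficiently large absolute constant.

\begin{algorithm}[H]
\caption{{\bf Mix}$(S,N)$}\label{AlgMix}
\begin{algorithmic}[1]
\STATE Let $S'$ consist of $t$ independent random subproducts of $S$. Let $A$ be the empty list.
\FOR{$t$ {\it phases}}
\STATE $T\gets AS'$.
\FOR{$t$ {\it rounds}}
\STATE Append to $T$ a random subproduct of $(T^{-1}T)^{99}$.
\ENDFOR
\STATE\label{Compress} Replace $A$ by a list of $t$ independent random subproducts of $(TT^{-1})^3$.
\ENDFOR
\STATE Return $A$.
\end{algorithmic}
\end{algorithm}

The algorithm never looks at the action. We may therefore analyze one orbit $X$ at a time. Let $\nu=|X|\le N$.

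\subsection{Collisions and Cuts}
Functions on $X$ are row vectors with the Euclidean norm. Let $P_g$ be the permutation matrix with $1_xP_g=1_{x^g}$. For $T=(g_1,\ldots,g_m)$, put
$$Z_T=\frac{I+P_{g_1}}2\cdots\frac{I+P_{g_m}}2,\qquad Q_T=Z_TZ_T^\top,\qquad \col(T)=\max_xQ_T(x,x).$$
Thus $Z_T=\mathbb E[P_w]$ for a random subproduct $w$ of $T$, and $Z_{T^{-1}}=Z_T^\top$. The entry $Q_T(x,x)$ is the collision probability of $x^w$. The matrix $Q_T$ is symmetric, stochastic and positive semidefinite. In particular, all its entries are at most $\col(T)$.

Define
$${\cal E}_T(f)=\|f\|^2-\|fZ_T\|^2,\qquad \partial_T(C)={\cal E}_T(1_C)=\sum_{x\in C,\ y\notin C}Q_T(x,y).$$
By the parallelogram law, appending an element $h$ gives
\begin{equation}\label{Append}
{\cal E}_{Th}(f)={\cal E}_T(f)+\tfrac14\|fZ_T(I-P_h)\|^2.
\end{equation}
So extending $T$ can only increase $\partial_T$, and can only decrease $Q_T$ in the semidefinite order. If $\langle T\rangle$ is transitive, then
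\begin{equation}\label{Half}
\partial_T(C)\ge1/2\qquad\text{for }\emptyset\ne C\ne X.
\end{equation}
Indeed, the first $g_i$ that moves $C$ contributes $|C\triangle C^{g_i}|/4$ in~(\ref{Append}).

\begin{lemma}\label{Close}
If $\col(T)\le1/s$ and $|C\triangle C'|\le s/2$, then $|C\triangle C'|\le2(\partial_T(C)+\partial_T(C'))$.
\end{lemma}
\begin{proof}
Let $U=C\triangle C'$. A pair separated by $U$ is separated by $C$ or by $C'$. Hence
$\partial_T(C)+\partial_T(C')\ge\partial_T(U)\ge|U|-|U|^2/s\ge|U|/2$.
\end{proof}

We also need a lower tail bound that does not depend on the length of the list.

\begin{lemma}\label{Tail}
Let $w$ be a random subproduct of any list $(g_1,\ldots,g_m)$. For a vector $f$, let $\Phi=\|fP_w-f\|^2$ and $\mu=\mathbb E[\Phi]$. Then $\Pr[\Phi\ge\mu/2]\ge1/20$.
\end{lemma}
\begin{proof}
Let $f_i=fP_{g_1^{e_1}\cdots g_i^{e_i}}$. Define deterministic vectors by $b_m=f$ and
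$$b_{i-1}=b_i(I+P_{g_i}^\top)/2,\qquad c_i=b_i(I-P_{g_i}^\top)/2.$$
Both vectors $b_{i-1}\pm c_i$ have norm $\|b_i\|$. Hence $c_i\perp b_{i-1}$ and $\|c_i\|^2=\|b_i\|^2-\|b_{i-1}\|^2$.

The sequence $\xi_i=\langle f_i,b_i\rangle$ is a martingale with increments
$$\xi_i-\xi_{i-1}=\pm\langle f_{i-1},c_i\rangle=\pm\langle f_{i-1}-b_{i-1},c_i\rangle.$$
Since $\Phi=2\|f\|^2-2\xi_m$, every $\xi_i$ has mean $\|f\|^2-\mu/2$. It follows that $\mathbb E\|f_i-b_i\|^2\le\mu$, and that $\|b_0\|^2\ge2\xi_0-\|f\|^2=\|f\|^2-\mu$. By Cauchy--Schwarz,
$${\rm Var}(\xi_m)\le\mu\sum_i\|c_i\|^2=\mu(\|f\|^2-\|b_0\|^2)\le\mu^2.$$
So $\mathbb E[\Phi^2]\le5\mu^2$, and the Paley--Zygmund inequality finishes the proof.
\end{proof}

Fix $\gamma=1/40000$ and $\epsilon=\gamma/16$. Given $s>0$, call $F\subseteq X$ {\it balanced} if $|F|\ge s/4$ and $|X\setminus F|\ge s/4$. For a balanced set $F$, let
$$\kappa_T(F)=\min\{\partial_T(C):|C\triangle F|\le s/5\}.$$

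\begin{lemma}\label{Double}
Suppose $\langle T\rangle$ is transitive, $\col(T)\le1/s$, $F$ is balanced and $\partial_T(F)\le\gamma s$. With probability at least $1/20$, one round at least doubles $\kappa_T(F)$.
\end{lemma}
\begin{proof}
We omit the subscript $T$. Let $C$ attain the minimum $\kappa=\kappa(F)$. By~(\ref{Half}), $1/2\le\kappa\le\gamma s$. Lemma~\ref{Close} gives $|C\triangle F|\le4\gamma s$. So after moving any one point into or out of $C$, the set is within $4\gamma s+1\le6\gamma s\le s/5$ of $F$, and its boundary is not smaller.

Let $p(y)$ be the probability that one step of $Q$ from $y$ crosses the cut $(C,X\setminus C)$. Moving $y$ changes the boundary by $1-Q(y,y)-2p(y)$. Therefore $p(y)\le1/2$ for all $y$, which implies $p(y)+p(z)\le\frac12+2p(y)p(z)$. The sum of $p$ over either side of the cut is $\kappa$, so
\begin{equation}\label{Adjacent}
\sum_yp(y)^2=\sum_{y\in C,\ z\notin C}Q(y,z)\big(p(y)+p(z)\big)\le\frac\kappa2+\frac{2\kappa^2}s.
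\end{equation}

Start a $100$-step walk of $Q$ with mass one at every point. The walks that cross the cut at step $i$ have mass $2\kappa$. Those that cross at both steps $i$ and $i+1$ have the mass in~(\ref{Adjacent}). For $j\ge i+2$, those that cross at both steps $i$ and $j$ have mass
$$\sum_{y,z}p(y)Q^{j-i-1}(y,z)p(z)\le4\kappa^2/s.$$
For an integer $k\ge0$, the indicator of $k=1$ is at least $k-2\binom k2$. Hence the walks with exactly one crossing have mass at least
$$200\kappa-99\kappa-2\binom{100}2\frac{4\kappa^2}s\ge100\kappa.$$
Such walks start and end on different sides, so $2\cdot1_C(I-Q^{100})1_C^\top\ge100\kappa$.

The appended element $h$ has $\mathbb E[P_h]=(Z^\top Z)^{99}$. Thus
$$\mathbb E\|1_CZ(I-P_h)\|^2=2\cdot1_C(Q-Q^{100})1_C^\top\ge98\kappa.$$
By Lemma~\ref{Tail}, with probability at least $1/20$ we have $\|1_CZ(I-P_h)\|\ge7\sqrt\kappa$. Assume this, and take any $C'$ with $|C'\triangle F|\le s/5$. If $\partial(C')\ge2\kappa$, there is nothing to prove for $C'$. Otherwise, Lemma~\ref{Close} gives $|C\triangle C'|\le6\kappa$, and so
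$$\|1_{C'}Z(I-P_h)\|\ge7\sqrt\kappa-2\sqrt{6\kappa}\ge2\sqrt\kappa.$$
By~(\ref{Append}), $\partial_{Th}(C')\ge2\kappa$.
\end{proof}

The next lemma shows that, if a collision probability fails to drop, then a set determined at the start of the phase has a small boundary.

\begin{lemma}\label{Flat}
Let $\col(T_0)\le1/s$ and $s\le2\nu/3$. Put $F_x=\{y:Q_{T_0}(x,y)>1/(2s)\}$. If $T$ extends $T_0$ and $Q_T^3(x,x)\ge(1-\epsilon)/s$, then $F_x$ is balanced and $\partial_T(F_x)\le\gamma s$.
\end{lemma}
\begin{proof}
Write $Q=Q_T$ and $Q_0=Q_{T_0}$. We have
$$(1-\epsilon)/s\le Q^3(x,x)\le Q^2(x,x)\le Q(x,x)\le Q_0(x,x)\le1/s.$$
The vectors $u=s1_xQ$ and $u_0=s1_xQ_0$ have entries in $[0,1]$ that sum to $s$. Since $0\preceq Q_0-Q\preceq I$, we have $(Q_0-Q)^2\preceq Q_0-Q$. Therefore
$$\|u_0-u\|^2\le\epsilon s,\qquad (1-\epsilon)s\le\|u\|^2\le s,\qquad{\cal E}_T(u)\le\epsilon s.$$
The middle bound gives $\sum_yu(y)(1-u(y))\le\epsilon s$, so $u$ is within $\sqrt{\epsilon s}$ of a $0/1$ vector. As $1_{F_x}$ is a $0/1$ vector nearest to $u_0$, we get $\|1_{F_x}-u_0\|\le2\sqrt{\epsilon s}$ and $\|1_{F_x}-u\|\le3\sqrt{\epsilon s}$.

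It follows that $3s/4\le|F_x|\le5s/4$, so $F_x$ is balanced. Finally, $\sqrt{{\cal E}_T}$ is a seminorm bounded by $\|\cdot\|$. Hence $\partial_T(F_x)\le16\epsilon s=\gamma s$.
\end{proof}

\subsection{Proof of Correctness and Complexity}
\noindent{\bf Correctness:} Call an event {\it negligible} if its probability is at most $N^{O(1)}2^{-\Omega(t)}$, with constants independent of $c_1$. Over all orbits we will exclude $O(tN)$ negligible events. Their total probability is at most $1/N$ when $c_1$ is large.

By Lemma~\ref{Merge}, we may assume that $\langle S'\rangle$ is transitive on $X$. Consider a phase that begins with $\col(A)\le1/s$, where $s\le2\nu/3$. We show that it ends with $\col(A)\le\theta:=(1-\epsilon/2)/s$.

Let $T_0=AS'$, and suppose $F_x$ is balanced. The quantity $\kappa_T(F_x)$ is nondecreasing and lies in $[1/2,N]$, so it doubles at most $\log N+1$ times. By Lemma~\ref{Double} and a Chernoff bound, the event that $\partial_T(F_x)\le\gamma s$ after all $t$ rounds is negligible. By Lemma~\ref{Flat}, we may thus assume that all diagonal entries of $Q_T^3$ are below $(1-\epsilon)/s$. Since $Q_T^3$ is positive semidefinite, so are all its entries.

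Each element $a$ drawn in step~\ref{Compress} has $\mathbb E[P_a]=Q_T^3$. Hence, for every $f$,
\begin{equation}\label{Step}
\mathbb E\|f(I+P_a)/2\|^2=\tfrac12\big(\|f\|^2+fQ_T^3f^\top\big).
\end{equation}
Let $z_i=\|1_xZ_{(a_1,\ldots,a_i)}\|^2$, a nonincreasing sequence with $z_0=1$. A probability vector $f$ has $fQ_T^3f^\top\le(1-\epsilon)/s\le(1-\epsilon/2)\theta$. So when $z_i>\theta$, the conditional expectation of $z_{i+1}$ is at most $(1-\epsilon/4)z_i$. Therefore $\mathbb E[z_t\cdot1_{z_t>\theta}]\le(1-\epsilon/4)^t$, and the event $z_t>\theta$ is negligible. This proves the claim about the phase.

By induction, after $j$ phases $\col(A)\le\max\{(1-\epsilon/2)^j,\ 3/(2\nu)\}$. In the last phase, therefore, $Q_T$ has trace at most $3/2$. Its eigenvalues on the space orthogonal to the constants are then at most $1/2$. By~(\ref{Step}), the final list satisfies
$$\mathbb E\|1_xZ_A-\nu^{-1}1_X\|^2\le(9/16)^t.$$
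Outside a negligible event, every entry of $1_xZ_A$ is within $N^{-2}$ of $1/\nu$, as required.

\medskip\noindent{\bf Complexity:} Computing $S'$ takes $O(dt)$ operations. Every later list has length $O(t)$, and $O(t^2)$ subproducts are formed. The total is $O(dt+t^3)$, which proves Theorem~\ref{Mix}.

\section{Testing Solvability}\label{SecSolv}
This section proves Theorem~\ref{Solv}. We follow the derived series, but preserve only the orbits on triples.

\begin{algorithm}[H]
\caption{Solvability Test}
\begin{algorithmic}[1]
\FOR{$\lceil\frac52\log_3n\rceil$ iterations}
\STATE $A\gets{\bf Mix}(S,n^6)$.
\STATE Replace $S$ by $\Theta(\log n)$ commutators $a^{-1}b^{-1}ab$, where all the elements $a,b$ are independent random subproducts of $A$.
\ENDFOR
\STATE Accept if every element of $S$ is the identity. Otherwise, Reject.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{Comm}
Let $K=\langle S\rangle$ before an iteration. With probability at least $1-2n^{-6}$, the new list generates a group with the same orbits on $\Omega^3$ as $K'$.
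\end{lemma}
\begin{proof}
Let $X=\Omega^3$, and assume that the conclusion of Theorem~\ref{Mix} holds for the action of $K$ on $X^2$.

First take $a,b$ uniform in $K$, and let $R=\mathbb E[P_{a^{-1}b^{-1}ab}]$ on $X$. On a complex irreducible constituent with character $\chi$, Schur's lemma and the orthogonality relations show that $R$ is the scalar $1/\chi(1)^2$. So $R$ is the identity on the $K'$-invariant functions and has norm at most $1/4$ on their orthogonal complement.

Let $C\ne\emptyset$ be at most half of a $K'$-orbit. The invariant part of $1_C$ has squared norm at most $|C|/2$, so $1_CR1_C^\top\le5|C|/8$. Thus some $y\in C$ is mapped outside $C$ with probability at least $3/8$.

The event $y^{a^{-1}b^{-1}ab}=z$ is the disjoint union, over $y_1,y_2,y_3\in X$, of the events
$$(y_1,y_2)^a=(y,y_3)\quad\text{and}\quad(y_2,y_3)^b=(y_1,z).$$
Replacing $a,b$ by independent random subproducts of $A$ therefore multiplies its probability by at least $(1-n^{-6})^2\ge2/3$. So each new commutator moves $C$ with probability at least $1/4$. Now apply Lemma~\ref{Merge} to $K'$.
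\end{proof}

\noindent{\bf Completeness:} After $j$ iterations, $S$ lies in the $j$th derived subgroup of $G$. By~\ref{FDix}, a solvable group is always accepted.

\medskip\noindent{\bf Soundness:} With probability at least $1-1/n$, the conclusion of Lemma~\ref{Comm} holds in every iteration. If $K$ is nonsolvable, then so is $K'$, and by~\ref{FClo} so is the group generated by the new list. Hence, if $G$ is nonsolvable, the final list generates a nontrivial group and the algorithm rejects.

\medskip\noindent{\bf Complexity:} The first iteration takes time $O(dn\log n+n\log^3n)$, and each later one takes $O(n\log^3n)$. This proves Theorem~\ref{Solv}.

\section{Pointwise Stabilizers}\label{SecStab}
We next show how to work with the stabilizer of a few points in an arbitrary permutation group. We may not obtain generators for the whole stabilizer. We obtain a subgroup that is transitive on the cosets of any fixed subgroup of small index.

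\begin{lemma}\label{OnePoint}
Given $d$ generators of $K\le\Sym(\Omega)$, a point $\alpha$ and $N\ge n$, we can compute in time $O(dn\log N+n\log^3N)$ a list of $O(\log N)$ elements that generate a subgroup $K^\circ\le K_\alpha$. For every fixed $M\le K_\alpha$ with $|K:M|\le N$, the following hold with probability at least $1-2/N$:
\begin{enumerate}
\item $MK^\circ=K_\alpha$.
\item For every $\beta\in\alpha^K$, the algorithm has recorded a word $u_\beta$ of length $O(\log N)$ in stored elements of $K$, with $\alpha^{u_\beta}=\beta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Run {\bf Mix} to get $A=(a_1,\ldots,a_t)$, and assume that it succeeds for the action on the right cosets of $M$. Compute $O_0=\{\alpha\}$ and $O_i=O_{i-1}\cup O_{i-1}^{a_i}$, recording how each point is first reached. Then $O_t=\alpha^K$, which gives the words $u_\beta$. (If $O_t\ne\alpha^K$, output the identity.)

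Output $\Theta(\log N)$ independent elements $h=gu_{\alpha^g}^{-1}$, where $g$ is a random subproduct of $A$. Each lies in $K_\alpha$. For cosets $y,z$ of $M$ inside $K_\alpha$, we have $y^h=z$ exactly when $y^g=z^{u_\beta}$ for some $\beta$. These $|K:K_\alpha|$ events are disjoint, so
$$\Pr[y^h=z]\ge\frac{1-1/N}{|K_\alpha:M|}.$$
Thus the hypothesis of Lemma~\ref{Merge} holds for $K_\alpha$ on these cosets. Except with probability $1/N$, the group $K^\circ$ is transitive on them, which is item~1.
\end{proof}

\begin{lemma}\label{Stab}
Let $B\subseteq\Omega$, $H=G_{(B)}$, $k\ge1$ and $0<\eta<1$. In time $dn(|B|+k+\log(n/\eta))^{O(1)}$, and with error probability at most $\eta$, we can:
\begin{enumerate}
\item Compute $|G:H|$.
\item Given $g\in\Sym(\Omega)$, find $u\in G$ that agrees with $g$ on $B$, or report that none exists.
\item Compute generators of a subgroup $H_0\le H$ that has the same orbits as $H$ on $\Omega^k$, and the same image as $H$ under any one fixed homomorphism $H\to\mathbb F_2^k$.
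\end{enumerate}
\end{lemma}
\begin{proof}
The case $B=\emptyset$ is trivial. Let $B=\{\beta_1,\ldots,\beta_b\}$, let $G_j$ be the stabilizer of $\beta_1,\ldots,\beta_j$, and put $N=\lceil6b\,n^{b+k}/\eta\rceil$. Starting with $K_0=G$, obtain $K_{j+1}$ by applying Lemma~\ref{OnePoint} to $K_j$ and $\beta_{j+1}$. Set $H_0=K_b$.

Fix $M\le H$ with $|G:M|\le N$, and suppose $MK_j=G_j$. Intersecting with $G_{j+1}\ge M$ gives $M(K_j)_{\beta_{j+1}}=G_{j+1}$. The subgroup $M\cap K_j$ has index at most $N$ in $K_j$. So, except with probability $2/N$, we have $(M\cap K_j)K_{j+1}=(K_j)_{\beta_{j+1}}$, and hence $MK_{j+1}=G_{j+1}$. By induction, $MK_j=G_j$ for all $j$, except with probability $2b/N$.

Apply this to the stabilizers in $H$ of the $n^k$ tuples, to the kernel of the homomorphism, and to $H$ itself. The total error is at most $\eta$. The first two choices give item~3. The last shows that $K_j$ and $G_j$ have the same orbit of $\beta_{j+1}$. The product of these orbit sizes is $|G:H|$.

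For item~2, process $j=0,\ldots,b-1$. If $\beta=\beta_{j+1}^g$ is outside that orbit, no $u$ exists. Otherwise replace $g$ by $gu_\beta^{-1}$. The product of the words used, in reverse order, is $u$.
\end{proof}

In particular, we can compute the orbits of $H$ on $\Omega$. By adding up to five points to $B$, we can also test $6$-transitivity on an orbit and transitivity on a product of two orbits.

\section{Order and Membership}\label{SecOrder}
This section proves Theorem~\ref{Order}.

\subsection{The Algorithm}
Let $\lambda\ge\max\{\lambda_0,\log n\}$ be an integer, where $\lambda_0$ is a large absolute constant. It serves as a guess for an upper bound on $\ell(G)$. Put $D=2\lambda^3$, and let $\tau\in\{D,2D,\ldots,(\lambda+1)D\}$.

For a group $K\le\Sym(\Omega)$ that preserves sets $\Delta_1,\ldots,\Delta_r$, we use two tests.
\begin{description}
\item[Surjectivity test.] Check that each $\Delta_i$ has size at least $8$, that $K$ is $6$-transitive on it, and that $K$ is transitive on $\Delta_i\times\Delta_j$ for $i\ne j$.
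\item[Injectivity test.] Choose a point $x$ in each $K$-orbit on $\Omega$. Consider the sets $\Delta_i$ with $|\Delta_i|\le|x^K|$, and let $\rho(x)$ be the union of the $K_x$-orbits of size at most $\lambda$ in these sets. Check that $|\rho(x)|\le\lambda$ and that $K_{(\rho(x))}$ fixes $x$.
\end{description}
Both tests depend only on the orbits of $K$ on $\Omega^{\lambda+1}$.

In the following algorithm, $H$ always means $G_{(B)}$ for the current set $B$. All questions about orbits are answered by Lemma~\ref{Stab}.

\begin{algorithm}[H]
\caption{{\bf Model}$(G,\lambda,\tau)$}\label{AlgModel}
\begin{algorithmic}[1]
\STATE $B\gets\emptyset$, $W\gets\Omega$, $r\gets0$.
\WHILE{$H$ moves a point of $W$}
\STATE Let $O$ be a smallest $H$-orbit in $W$ with $|O|>1$.
\IF{$|O|\ge\tau$ and $H$ is $6$-transitive on $O$}
\STATE\label{Giant1} Add $\lambda+1$ points of $O$ to $B$. Set $r\gets r+1$ and $\Delta_r\gets O\setminus B$.
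\STATE\label{Giant2} Choose $\delta\in\Delta_r$. Delete from $W$ every $H$-orbit on which $H_\delta$ is intransitive.
\ELSE
\STATE\label{Ordinary} Add one point of $O$ to $B$.
\ENDIF
\STATE\label{Budget} {\bf if} $|B|>\lambda^6$ or $r>\lambda$ {\bf then} Reject.
\ENDWHILE
\STATE Compute $H_0$ by Lemma~\ref{Stab}, with $k=\lambda+1$ and the homomorphism $\sgn$. Set $V\gets\sgn(H_0)$.
\STATE {\bf if} $H_0$ fails either test {\bf then} Reject.
\STATE Accept, and output $|G:H|\cdot|\Gamma(\Delta,V)|$.
\end{algorithmic}
\end{algorithm}

The main algorithm starts with the smallest allowed $\lambda$ and tries every $\tau$. It doubles $\lambda$ until some run accepts.

\subsection{Groups of Small Composition Length}
Throughout this subsection, $\lambda\ge\ell(G)$. By the pigeonhole principle, there is an allowed $\tau$ such that $G$ has no composition factor $\Alt(m)$ with $\tau\le m<\tau+D$. Fix this $\tau$. The objects defined below are used only in the analysis.

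\begin{lemma}\label{Struct}
The group $G$ has a normal subgroup $E=\Alt(\Sigma_1)\times\cdots\times\Alt(\Sigma_{r_0})$, with $0\le r_0\le\lambda$ and $|\Sigma_i|\ge\tau+D$, such that every composition factor of $G/E$ has order less than $\tau!/2$. In particular, $\log|G:E|=O(\lambda^5\log\lambda)$.
\end{lemma}
\begin{proof}
Let $L$ be a composition factor of $G$, and let $M\le G$ be minimal among the subgroups that map onto $L$. By minimality, the kernel lies in every maximal subgroup of $M$. Since $M$ moves a point, one of these has index at most $n$. So $L$ has a faithful primitive action of degree at most $n$. By~\ref{FCam}, either $L$ is alternating or $|L|\le2^{O(\lambda^2)}<\tau!/2$. It remains to locate the factors $\Alt(m)$ with $m\ge\tau$.

By~\ref{FFit}, $G/F^*(G)$ embeds in the product of the outer automorphism groups of the chief factors. Each of these is $\Out(L)\wr\Sym(k)$ for a nonabelian simple $L$, or $\GL_k(p)$, with $k\le\lambda$. By~\ref{FCam}, the first kind has no section $\Alt(m)$ with $m\ge\tau$.

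For the second kind, choose $q\in\{3,5\}$ with $q\ne p$. A $q$-subgroup of $\GL_k(p)$ is monomial over the algebraic closure. It is thus an extension of an abelian group with at most $k$ generators by a $q$-subgroup of $\Sym(k)$, which has order at most $q^k$. So it is generated by $2k$ elements. Since $\Alt(m)$ contains an elementary abelian $q$-group of rank $\lfloor m/q\rfloor$, a section $\Alt(m)$ of $\GL_k(p)$ has $m<5(2k+1)<\tau$.

Hence every factor $\Alt(m)$ with $m\ge\tau$ is the central quotient of a component. Suppose this component is the double cover. By~\ref{FInd}, the image in $\Alt(m)$ of each of its point stabilizers contains a double transposition. By~\ref{FSch}, the stabilizer then contains the central involution. That involution fixes all of $\Omega$, which is impossible. So these components are simple, and we take $E$ to be their product.
\end{proof}

Call the elements of the disjoint union $\Sigma=\bigcup_i\Sigma_i$ {\it letters}. By~\ref{FSch}, conjugation gives an action of $G$ on $\Sigma$ that extends the natural action of $E$ and permutes the sets $\Sigma_i$.

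For $x\in\Omega$, let $\sigma_i(x)$ be the complement in $\Sigma_i$ of the largest orbit of $\Alt(\Sigma_i)_x$. The {\it support} of $x$ is $\sigma(x)=\bigcup_i\sigma_i(x)$. We have
\begin{equation}\label{Support}
\sigma(x^g)=\sigma(x)^g\ \ (g\in G),\qquad E_{(\sigma(x))}\text{ fixes }x,\qquad|\sigma(x)|\le\lambda.
\end{equation}
The first two statements, and the bound $|\sigma_i(x)|\le\lambda$, follow from the definition and~\ref{FInd}. The third follows from
$n\ge|x^E|\ge\prod_i\binom{|\Sigma_i|}{|\sigma_i(x)|}\ge2^{|\sigma(x)|}$.
In particular, for $c\in E$, the point $x^c$ depends only on the restriction of $c$ to $\sigma(x)$.

For the current set $B$, let $Y=\bigcup_{\beta\in B}\sigma(\beta)$. By~(\ref{Support}), $H$ stabilizes $Y$ and contains $E_{(Y)}$. Call a point $x$, and also its $H$-orbit, {\it bound} if $\sigma(x)\subseteq Y$, and {\it free} otherwise. Call an orbit $O$ {\it natural} if, for some $i$, the map $y\mapsto\sigma(y)\setminus Y$ is a bijection from $O$ to the single letters of $\Sigma_i\setminus Y$.

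\begin{lemma}\label{Descent}
Suppose $|Y|<D$, and let $O=x^H$ be free but not natural. After $x$ is added to $B$, the set $O$ contains a free orbit of size at most $|O|/2$.
\end{lemma}
\begin{proof}
Put $m_j=|\Sigma_j\setminus Y|\ge\tau$, $s_j=|\sigma_j(x)\setminus Y|$ and $s=\sum_js_j$. Choose $a\in\sigma_i(x)\setminus Y$ for some $i$. For distinct $b,b'\in\Sigma_i\setminus(Y\cup\sigma(x))$, let $x(a,b)$ be the image of $x$ under the $3$-cycle $(a\ b\ b')\in E_{(Y)}$. This point does not depend on $b'$, and it lies in $O$. Its support contains $b$, so it is still free after $x$ is added to $B$.

For $h\in H_x$, we have $x(a,b)^h=x(a^h,b^h)$. There are at most $s$ choices for $a^h$, and then at most $m_i$ for $b^h$. So the $H_x$-orbit of $x(a,b)$ has size at most $sm_i$. We show that $|O|\ge2sm_i$.

\smallskip\noindent{\bf Case I.} $s=1$. The orbit $O$ maps equivariantly onto $a^H$, which is a disjoint union of images of $\Sigma_i\setminus Y$. So $|O|$ is a multiple of $m_i$. Since $O$ is not natural, $|O|\ge2m_i$.

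\smallskip\noindent{\bf Case II.} $s\ge2$. Counting the images of $\sigma(x)$ under $E_{(Y)}$ gives
$$|O|\ge\prod_j\binom{m_j}{s_j}\ge\frac{m_i(\tau-1)}2\ge2\lambda m_i\ge2sm_i.\qedhere$$
\end{proof}

\begin{lemma}\label{Loop}
The loop of Algorithm~\ref{AlgModel} ends without rejecting. After renumbering the sets $\Sigma_i$, the following hold after every iteration:
\begin{enumerate}
\item\label{I1} $|Y|<D$.
\item\label{I2} For $i\le r$, the map $y\mapsto\sigma(y)\setminus Y$ identifies $\Delta_i$ with $\Sigma_i\setminus Y$ as an $H$-set, and $|Y\cap\Sigma_i|\ge\lambda+1$.
\item\label{I3} $W=\{x:\sigma_i(x)\subseteq Y\text{ for all }i\le r\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on the number of iterations. First we show that steps~\ref{Giant1}--\ref{Giant2} are executed exactly when $O$ is natural.

A natural orbit has size at least $\tau$, and $E_{(Y)}$ is $6$-transitive on it. On any other free orbit, $H$ is not even $2$-transitive, by Lemma~\ref{Descent}. On a bound orbit, $H$ acts through $H/E_{(Y)}$, an extension of a subgroup of $\Sym(Y)$ by a subgroup of $G/E$. By item~\ref{I1} and Lemma~\ref{Struct}, neither has a section $\Alt(\tau)$. So by~\ref{FCam} a bound orbit fails the condition.

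Suppose $O$ is natural. By item~\ref{I3}, its set of letters has not been used before, and we number it $\Sigma_r$ for the new $r$. Step~\ref{Giant1} adds exactly $\lambda+1$ letters of $\Sigma_r$ to $Y$. Later points of $B$ come from $W$, so they add no letters of $\Sigma_1,\ldots,\Sigma_r$. This maintains item~\ref{I2}, and shows that $r\le r_0\le\lambda$.

For item~\ref{I1}, consider the minimum size of a free orbit in $W$. A free orbit has more than one point. So whenever step~\ref{Ordinary} adds a free point, $|O|$ equals this minimum, and by Lemma~\ref{Descent} the minimum is at least halved. Adding a bound point leaves $Y$ unchanged and cannot increase the minimum. Thus step~\ref{Ordinary} adds at most $\lambda$ free points for each value of $r$. Consequently,
$$|Y|\le(\lambda+1)\lambda^2+\lambda(\lambda+1)<D.$$

For item~\ref{I3}, let $a$ be the letter of $\delta$ in step~\ref{Giant2}, so that $H_\delta=H_a$. Put $J=\Alt(\Sigma_r\setminus Y)$. It is transitive on $a^H$, so $H=JH_a$. If $\sigma_r(x)\subseteq Y$, then $J$ acts trivially on $x^H$, and so $H_a$ is transitive on $x^H$. Otherwise, $x^J$ contains both a point whose support includes $a$ and a point whose support does not. Then $H_a$ is intransitive on $x^H$. So exactly the right orbits are deleted.

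It remains to count the bound points added. Each at least halves one of the two factors in
$$|H:E_{(Y)}|=|HE:E|\cdot|H\cap E:E_{(Y)}|.$$
The first factor starts at $|G:E|$ and never increases. The second is always at most $D!$, and it can increase only in the $O(\lambda^2)$ iterations that change $Y$. Hence
$$|B|\le\log|G:E|+O(\lambda^2\log D!)=O(\lambda^5\log\lambda)\le\lambda^6,$$
and step~\ref{Budget} does not reject.
\end{proof}

\subsection{Proof of Correctness and Complexity}
We first assume that every call to Lemma~\ref{Stab} is answered correctly. Then $H_0$ passes the two tests exactly when $H$ does, and $V=\sgn(H)$.

\medskip\noindent{\bf Completeness:} Let $\lambda\ge\ell(G)$, and choose $\tau$ as in the previous subsection. We show that Algorithm~\ref{AlgModel} accepts. By Lemma~\ref{Loop}, it leaves the loop with $H$ fixing $W$ pointwise. The surjectivity test passes because $H\ge E_{(Y)}$.

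We next identify $\rho(x)$. For $i\le r$, the group $H_x$ stabilizes $\sigma_i(x)\setminus Y$. By~(\ref{Support}), it is transitive on the rest of $\Sigma_i\setminus Y$, which has more than $\lambda$ letters. Also, $\sigma_i(x)\not\subseteq Y$ implies $|x^H|\ge|\Delta_i|$. Hence $\rho(x)$ corresponds exactly to $\bigcup_{i\le r}\sigma_i(x)\setminus Y$, and $|\rho(x)|\le\lambda$.

Let $E_0=\prod_{i\le r}\Alt(\Sigma_i)$, which is normalized by $H$. For any point $z$, an element of $E_0$ can move the sets $\sigma_i(z)$, $i\le r$, onto any prescribed subsets of $Y\cap\Sigma_i$ of the same sizes. The image of $z$ then lies in $W$, so $H$ fixes it. Taking $z\in\Delta_i$ shows that $H$ stabilizes every subset of $Y\cap\Sigma_i$ of size $|\sigma_i(z)|$. Since $1\le|\sigma_i(z)|<|Y\cap\Sigma_i|$, the group $H$ fixes $Y\cap\Sigma_i$ pointwise.

Now let $h\in H_{(\rho(x))}$, and choose $c\in E_0$ with $x^c\in W$. For $i\le r$, the element $h$ fixes every letter of $\sigma_i(x)$ and of $\sigma_i(x)^c$. So the elements $hch^{-1}$ and $c$ of $E_0$ agree on $\sigma(x)$, and by~(\ref{Support}) they have the same image of $x$. Therefore
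$$x^{hc}=x^{ch}=x^c,$$
which gives $x^h=x$. The injectivity test passes.

\medskip\noindent{\bf Soundness:} Suppose a run accepts, for any $G$, $\lambda$ and $\tau$. Let $\Psi$ be the restriction of $H$ to $\Delta$. By Lemma~\ref{Onto}, its image is $\Gamma(\Delta,V)$. Its kernel lies in every $H_{(\rho(x))}$, so it fixes a point in each $H$-orbit. The kernel is normal, so it fixes all points. Thus $\Psi$ is an isomorphism, and the output is $|G|$. The same argument applies to $H_0$, and hence $H_0=H$.

\medskip\noindent{\bf Membership:} After an accepting run, use Lemma~\ref{Stab} to find $u\in G$ that agrees with $g$ on $B$. If there is none, then $g\notin G$. Otherwise put $g_0=gu^{-1}$, so that $g\in G$ exactly when $g_0\in H$. Answer yes if and only if:
\begin{enumerate}
\item $g_0$ preserves every $H$-orbit and $\sgn(g_0)\in V$, and
\item $K=\langle H_0,g_0\rangle$ passes the injectivity test.
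\end{enumerate}
If $g_0\in H$, both conditions hold. Conversely, they imply that restriction embeds $K$ in $\Gamma(\Delta,V)$. Then $|K|\le|H|$, so $K=H$ and $g_0\in H$.

\medskip\noindent{\bf Complexity:} Use $\eta=2^{-4\lambda}$ in every call to Lemma~\ref{Stab}. The loop and the surjectivity test make $\lambda^{O(1)}$ calls, each taking time $dn\lambda^{O(1)}$.

For the injectivity test at $x$, restrict the generators to the union of $x^K$ and the sets $\Delta_i$ with $|\Delta_i|\le|x^K|$. This invariant set has at most $(\lambda+1)|x^K|$ points, and two calls on it perform the test. Summing over the orbits gives time $dn\lambda^{O(1)}$.

For each $\lambda$ there are at most $n\lambda^{O(1)}\le2^{2\lambda}$ calls in all. So the total error probability is at most $\sum_\lambda2^{-2\lambda}\le1/n$. If no call errs, the algorithm stops with $\lambda=O(\ell(G)+\log n)$. The order is a product of $O(n)$ integers of size at most $n$, and fast integer multiplication expands it in nearly linear time. This proves Theorem~\ref{Order}.

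\end{document}
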